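\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\IR}{\mathbb R}
\newcommand{\Sn}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\bi}{\mathbf i}
\newcommand{\Rc}{\mathring R}
\newcommand{\eps}{\varepsilon}

\title[Uniqueness of the B\"ohm metrics]{Uniqueness of the B\"ohm Metrics and Rigidity of Quotient Cylinders via a Hardy Inequality}
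\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For large and comparable $p$ and $q$, we prove that B\"ohm's metrics are the only complete Ricci-flat metrics asymptotic to the cone over $\Sn^p\times\Sn^q$. We also prove that no complete steady gradient Ricci soliton is asymptotic to a quotient cylinder $\IR\times(\Sn^{n-1}/\Gamma)$ with $1<|\Gamma|\le n^\delta$, where $\delta>0$ is universal. Nothing is assumed about curvature sign, symmetry, holonomy or topology.

Both results come from one rigidity theorem, which combines a Bochner identity for maps with a Hardy inequality whose constant grows quadratically in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a connected Riemannian manifold and $f\in C^\infty(M)$. The triple $(M,g,f)$ is a steady gradient Ricci soliton if
\[
 \Ric=\nabla^2f .
\]
Ricci-flat metrics are the case of constant $f$. These spaces model singularities of the Ricci flow and of sequences of Einstein metrics, and what one knows about such a model is usually its geometry at infinity. One therefore asks: does the geometry at infinity determine the soliton, if nothing is known about its interior?

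For the Bryant soliton the answer is yes. Brendle proved this in dimension three~\cite{Br13}, and in higher dimensions under positive sectional curvature~\cite{Br14}. Chan--Lai~\cite{CL} recently removed the curvature assumption, using the exponential asymptotics of Bamler--Lai~\cite{BL} and the positive mass theorem. Their argument needs a conformally flat model whose end is simply connected. In this paper we develop a method, valid in high dimensions, that needs neither.

Our first application concerns the Ricci-flat relatives of the Bryant soliton. Let $p,q\ge2$ and $n=p+q+1$. The cone $C_{p,q}$ with metric
\[
 g_C=dr^2+r^2(g_1+g_2),\qquad g_1=\tfrac{p-1}{n-2}\,g_{\Sn^p},\quad g_2=\tfrac{q-1}{n-2}\,g_{\Sn^q},
\]
is Ricci-flat. B\"ohm~\cite{Bo} found complete Ricci-flat metrics on $\IR^{p+1}\times\Sn^q$ and on $\Sn^p\times\IR^{q+1}$ that are invariant under $SO(p+1)\times SO(q+1)$ and asymptotic to $C_{p,q}$. Formally, their equations become those of the Bryant soliton as one sphere dimension tends to infinity. Their curvature takes both signs. They are the expected blow-up limits of the Ricci flow singularities constructed by Stolarski~\cite{St}.

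\begin{theorem}[Uniqueness of the B\"ohm metrics]\label{thm:bohm}
For every $\Lambda_0\ge1$ there is $n_0$ with the following property. Suppose $n=p+q+1\ge n_0$ and $\Lambda_0^{-1}\le p/q\le\Lambda_0$. Then every complete Ricci-flat manifold asymptotic to $C_{p,q}$ in the sense of Definition~\ref{def:asym} is, up to scaling, isometric to the B\"ohm metric on $\IR^{p+1}\times\Sn^q$ or on $\Sn^p\times\IR^{q+1}$.
\end{theorem}

This is an Einstein counterpart of the theorems of Simon--Solomon~\cite{SS} and Mazet~\cite{Ma} on minimal hypersurfaces asymptotic to quadratic cones. Earlier uniqueness theorems for non-flat asymptotically conical Ricci-flat metrics rely on additional structure: special holonomy~\cite{Kr,CH}, a spin structure~\cite{Na}, a torus action~\cite{ADN}, or a bound on the space of deformations~\cite{Law1}. As far as we know, Theorem~\ref{thm:bohm} is the first that assumes only the asymptotic cone.

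Our second application concerns the question, raised in~\cite{CL}, of which steady solitons are asymptotic to a quotient cylinder. The corresponding quotient of the Bryant soliton is singular at its tip. We show that for small groups it has no smooth replacement.

\begin{theorem}[Rigidity of quotient cylinders]\label{thm:quot}
There is a universal $\delta>0$ such that the following holds. If $\Gamma\subset O(n)$ acts freely on $\Sn^{n-1}$ and $1<|\Gamma|\le n^\delta$, then no complete smooth steady gradient Ricci soliton is asymptotic to $\IR\times(\Sn^{n-1}/\Gamma)$.
\end{theorem}

The obstruction is not topological. For example, when $n$ is even, $\mathbb{RP}^{n-1}$ bounds a disc bundle over a complex projective space. Some bound on $|\Gamma|$ is necessary, since Appleton~\cite{Ap} constructed smooth examples with $\Gamma=\mathbb Z_k$ for all even $n\ge4$ and $k>n/2$. In particular $\delta$ cannot exceed $1$.

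Our method gives nothing in low dimensions, and we have not computed $n_0$ or $\delta$. It also does not decide whether Appleton's solitons are unique. That question of~\cite{CL} remains open; see~\cite{DW,Law2} for uniqueness within Appleton's ansatz.

\subsection*{Sketch of proof}
We compare the unknown soliton $M$ with a model $\bar M$: a B\"ohm metric, the cone, or a quotient of the Bryant soliton. In Section~\ref{s:conv} we choose $\bar M$ so that the two ends agree almost to the order of the Green's function. We also construct a function $b$ on $M$ with
\[
 \Delta_fb^2=2n,\qquad |\nabla b|\le1 .
\]
In the Ricci-flat case this is the function studied by Biquard--Hein~\cite{BH}, and the gradient bound is of the type found by Weinberger~\cite{We} and Colding~\cite{Co}. For non-Ricci-flat solitons it follows from the scalar curvature comparison of Chan--Lai. It gives a Hardy inequality on $M$ with weight comparable to $n^2b^{-2}$. This is all that we know in advance about the interior of $M$.

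Suppose that there were a harmonic map $\Phi:M\to\bar M$ with bounded differential, asymptotic to the identity. Let $H$ measure its failure to be an isometry. We find a Bochner identity in which all terms linear in $H$ cancel and the flux at infinity vanishes. Its remaining terms are bounded by $Cn|H|^2b^{-2}$. With the Hardy inequality this gives, schematically,
\[
 n^2\int|H|^2b^{-2}\le C\int|\nabla d\Phi|^2\le Cn\int|H|^2b^{-2},
\]
so $H=0$ for large $n$.

We cannot produce such a map directly, because we know neither the topology nor the curvature of $M$. Instead we embed $\bar M$ in Euclidean space by solutions of linear equations, solve the same equations on $M$, and project back to $\bar M$. The projection is defined and has bounded differential outside a bad set. A De Giorgi argument, again using the Hardy inequality, bounds the bad set by $Cn^{-2}$ times the deviation on the good set. This is small enough to be absorbed, and in the end the bad set is empty.

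\section{Preliminaries}\label{s:prelim}

In this section we fix notation, prove the Hardy inequality, and state the rigidity theorem behind both applications.

On a complete steady soliton, $R+|\nabla f|^2$ is a constant $\sigma$, and $R\ge0$ by~\cite{Chen}. We rescale so that $\sigma\in\{0,1\}$, and set $f=0$ if $\sigma=0$. Our incomplete models will also satisfy these conditions. Write $\dv_f=e^{-f}\dv\, e^f$ and $\Delta_f=\dv_f\nabla$. \emph{All integrals are taken with respect to $e^f\,dV$.} Put $(\Rc h)_{ab}=R_{acbd}h^{cd}$, with the sign for which $\Rc g=\Ric$. Then
\begin{equation}\label{eq:soliton}
 \Delta_ff=\sigma,\qquad|\nabla f|^2\le\sigma,\qquad\dv_f\Ric=0,\qquad\Delta_f\Ric+2\Rc\Ric=0 .
\end{equation}

We write $|\cdot|$ for the Hilbert--Schmidt norm and $\|\cdot\|$ for the operator norm of a multilinear map. By the singular value decomposition, contracting two arguments of $S$ with a $2$-tensor $H$ on an $n$-dimensional space gives
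\begin{equation}\label{eq:nuclear}
 \|S\cdot H\|\le\sqrt n\,\|S\|\,|H| .
\end{equation}

\begin{definition}\label{def:asym}
A complete manifold is \emph{asymptotic to $C_{p,q}$} if the complement of a compact set is diffeomorphic to some $\{r>r_0\}\subset C_{p,q}$, and for some $\gamma>0$ we have $|\nabla^j(g-g_C)|=O(r^{-\gamma-j})$ for all $j\ge0$.

A complete noncompact steady soliton with $\sigma=1$ is \emph{asymptotic to $\IR\times(\Sn^{n-1}/\Gamma)$} if, for every divergent sequence $x_i$, the manifolds $(M,\frac{2R(x_i)}{n-1}g,x_i)$ converge smoothly to this cylinder with the metric $dz^2+2(n-2)g_{\Sn^{n-1}}$.
\end{definition}

\begin{remark}
The proof of Lemma~\ref{lem:hom} shows that the link of $C_{p,q}$ has no infinitesimal Einstein deformations. By Colding--Minicozzi~\cite{CM} and Cheeger--Tian~\cite{CT}, the first condition therefore holds whenever a complete Ricci-flat $n$-manifold has $C_{p,q}$ as one of its tangent cones at infinity.
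\end{remark}

A \emph{radial potential} is a smooth proper function $\rho:M\to(0,\infty)$ with
\[
 \Delta_f\rho=n,\qquad f=\sigma\rho/n,\qquad|\nabla\rho|^2\le2\rho .
\]
We then define
\[
 b=\sqrt{2\rho},\qquad\ell=(b^{-2}+\sigma n^{-2})^{-1/2},\qquad
 G=\begin{cases}b^{2-n}&\text{if }\sigma=0,\\ e^{-f}&\text{if }\sigma=1.\end{cases}
\]
Direct computation gives
\begin{equation}\label{eq:ell}
 \Delta_fb=\frac{n-|\nabla b|^2}{b},\quad\ell\le b,\quad\sigma\le\frac n\ell,\quad|\nabla\ell|\le1,\quad|\Delta_f\ell|\le\frac{n+3}{\ell}.
\end{equation}
The notation $S=\cO(w)$ means that $|\nabla^jS|=O(w\ell^{-j})$ at infinity for every $j\ge0$. No uniformity is required of these implied constants.

\begin{lemma}\label{lem:hardy}
The function $w=b^{-(n-2)/6}G^{2/3}$ satisfies $\Delta_fw\le-\frac{(n-2)^2}{12}b^{-2}w$. For every compactly supported Lipschitz function $\varphi$,
\begin{equation}\label{eq:hardy}
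 \int|\nabla\varphi|^2\ge\frac{(n-2)^2}{8}\int\varphi^2\ell^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
For $a>0$, equations \eqref{eq:soliton} and \eqref{eq:ell} give
\[
 \Delta_fb^{-a}\le-a(n-2-a)b^{-a-2},\qquad\Delta_fe^{-af}\le-\sigma a(1-a)e^{-af}.
\]
In particular $\Delta_fG\le0$. The first assertion follows because $\Delta_fv/v$ is convex in $\log v$ and $w=(b^{-(n-2)/2})^{1/3}G^{2/3}$. For the second, apply $\int|\nabla\varphi|^2\ge-\int\varphi^2\Delta_fv/v$ with $v=b^{-(n-2)/2}$ and with $v=e^{-f/2}$, and average. The case $v=e^{-f/2}$ is the spectral bound of Munteanu--Wang~\cite{MW}.
\end{proof}

\begin{definition}\label{def:model}
Let $\Lambda\ge1$. A steady soliton $(\bar M^n,\bar g,\bar f)$ with radial potential $\bar\rho$, possibly incomplete, is a \emph{$\Lambda$-model} if there is a smooth map $\iota:\bar M\to\IR^d$ such that $\bi=(\iota,\bar b,\bar f)$ satisfies:
\begin{enumerate}
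\item[(M1)] $\|\Rm\|\le\Lambda\bar b^{-2}$, and $\|\nabla^j\bar\rho\|\le\Lambda\bar b^{2-j}$ for $j=2,3,4$.
\item[(M2)] $\Delta_{\bar f}\iota_\nu=-K_\nu(\bar\rho)\iota_\nu$ for $1\le\nu\le d$, where $K_\nu\in C^\infty(0,\infty)$ and $|K_\nu(t)|+t|K_\nu'(t)|\le\Lambda n/t$.
\item[(M3)] $|\iota|\le\Lambda\bar b$, and $\|\nabla^j\bi\|\le\Lambda\bar b^{1-j}$ for $j=1,2,3$.
\item[(M4)] $|\bi(x)-\bi(x')|\ge\Lambda^{-1}\min\{d(x,x'),\bar b(x)\}$ for all $x,x'$.
\end{enumerate}
We also require that $\{\bar b>b_0\}$, for large $b_0$, is an asymptotically conical end with $\bar b/r\to1$ or the end of a quotient of the Bryant soliton. On this end the scale-invariant bounds (M1)--(M3) must extend to derivatives of all orders, with arbitrary constants.
\end{definition}

\begin{theorem}\label{thm:rigid}
There is a universal constant $A_0$ with the following property. Let $\bar M$ be a $\Lambda$-model of dimension $n\ge(2\Lambda)^{A_0}$. Let $(M^n,g,f)$ be a complete steady soliton with the same $\sigma$ and a radial potential $\rho$. Suppose that the complement of a compact set in $M$ is identified with $\{\bar b>b_0\}$ so that
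\begin{equation}\label{eq:fast}
 g-\bar g=\cO(G^{9/10}),\qquad\rho/\bar\rho-1=\cO(G^{9/10}).
\end{equation}
Then $(M,g)$ is isometric to $(\bar M,\bar g)$. In particular, $\bar M$ is complete.
\end{theorem}

\section{The models}\label{s:models}

In this section we verify Definition~\ref{def:model} for our two families. The point is that $\Lambda$ does not grow with the dimension. For large $n$ the relevant ODEs are singularly perturbed, and we use the following case of Fenichel's theorem~\cite[Theorem~9.1]{Fe}.

\begin{lemma}\label{lem:fenichel}
Consider a smooth system $\dot x=F(x,v,\eps,\kappa)$, $\eps\dot v=P(x,v,\eps,\kappa)$, where $x$ and the parameter $\kappa$ range over a neighborhood of a compact set whose $x$-slices are intervals. Suppose that at $v=v_0(\kappa)$ and $\eps=0$, the map $P$ vanishes and $D_vP$ is a negative multiple of the identity. Then for small $\eps>0$ there is a locally invariant graph $v=v_\eps(x)$ with $\|v_\eps-v_0\|_{C^6}\le C\eps$, uniformly in $\kappa$. It contains every orbit that stays in a fixed neighborhood of $\{v=v_0\}$ for all negative times.
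\end{lemma}

Let $\gamma_-<\gamma_+$ be the roots of $\gamma(n-2-\gamma)=2(n-2)$. For $n\ge12$ we have $2<\gamma_-<3$ and $\gamma_+>n-5$. Put $h_0=r^2(qg_1-pg_2)$.

\begin{proposition}\label{prop:bohm}
Let $p,q$ be as in Theorem~\ref{thm:bohm}, with $n_0$ large. The two B\"ohm metrics and $C_{p,q}$ minus its vertex are $\Lambda$-models, where $\Lambda$ depends only on $\Lambda_0$. For each $c\in\IR$, a rescaling $\bar g_c$ of one of them satisfies
\begin{equation}\label{eq:gc}
 \bar g_c=g_C+c\,r^{-\gamma_-}h_0+\cO(r^{-2\gamma_-}).
\end{equation}
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $\Lambda_0$. On $\IR^{p+1}\times\Sn^q$, write the metric as $dt^2+\alpha^2g_{\Sn^p}+\beta^2g_{\Sn^q}$ with $\alpha(0)=0$ and $\beta(0)=1$. The Einstein equations are
\begin{gather}
 \Delta\log\alpha=\frac{p-1}{\alpha^2},\qquad\Delta\log\beta=\frac{q-1}{\beta^2},\label{eq:bohm1}\\
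 \Bigl(p\frac{\alpha'}\alpha+q\frac{\beta'}\beta\Bigr)^2-p\frac{\alpha'^2}{\alpha^2}-q\frac{\beta'^2}{\beta^2}=\frac{p(p-1)}{\alpha^2}+\frac{q(q-1)}{\beta^2}.\label{eq:bohm2}
\end{gather}
Let $\rho_0(t)$ be the smooth solution of $\Delta\rho_0=n$ with $\rho_0(0)=0$. Set
\[
 s=\alpha^2,\quad x=\frac s{\beta^2},\quad\omega=\frac{d\beta^2}{ds},\quad\mu=2\frac{d\rho_0}{ds},\quad\Xi=\alpha'^2,\quad\eps=\frac1{p-1},\quad\kappa=\frac{q-1}{p-1}.
\]
By \eqref{eq:bohm2},
\[
 \Xi=\frac{1+\eps+\kappa(\kappa+\eps)x}{1+\eps+2(1+\eps)(\kappa+\eps)\omega x+\kappa(\kappa+\eps)\omega^2x^2}.
\]
Denoting $\alpha\,d/d\alpha$ by a dot, we obtain from \eqref{eq:bohm1}
\begin{gather*}
 \dot x=2x(1-\omega x),\qquad
 \eps\dot\omega=\frac{\kappa-\omega}{\Xi}-2\eps\omega(1-\omega x),\\
 \eps\dot\mu=\frac{1+\kappa+3\eps-(1+2\eps\Xi)\mu}{\Xi}.
\end{gather*}
Lemma~\ref{lem:fenichel} applies with $v=(\omega,\mu)$, $v_0=(\kappa,1+\kappa)$ and $0\le x\le x_*:=1/\kappa$. As $t\to0$, the B\"ohm orbit tends to $(0,\frac{q-1}{p+1},\frac n{p+1})$. Hence it lies on the invariant graph, as does the equilibrium $(x_*,\kappa,\frac{n-2}{p-1})$ that represents the cone. On the graph,
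\begin{equation}\label{eq:slow}
 1-\omega x=(x_*-x)(\kappa+O(1/n)).
\end{equation}
So $x$ increases from $0$ to $x_*$. The quantities $\omega$, $\mu$, $\Xi^{\pm1}$ and $(1-\Xi)/x$ are functions of $x$ with $C^5$ norm at most $C$. Since $dx/ds=\beta^{-2}(1-\omega x)$, their $j$-th derivatives in $s$ are bounded by $C\beta^{-2j}$. Moreover, $\beta^2$ is comparable to $1+s$. Finally, $dx/d\log\beta^2=(1-\omega x)/\omega$ and \eqref{eq:slow} give $x_*-x\le C\beta^{-3/2}$.

\emph{The radial potential.} The eigenvalues of $\nabla^2\rho_0$ are $\mu\Xi$, $\mu\Xi\omega x$ and $\Xi\dot\mu+\mu\Xi+\frac12\mu\dot\Xi$. They are uniformly Lipschitz in $x$ and equal $1$ at $x_*$. So $P=|\nabla\rho_0|^2-2\rho_0$ satisfies
\[
 \Delta P=2|\nabla^2\rho_0-\bar g|^2\le Cn\beta^{-3}.
\]
On the other hand, $\Delta\beta^{-1}=-(q-1-\beta'^2)\beta^{-3}$ and $\beta'^2=\omega^2x\Xi\le C$. Thus $P+C\beta^{-1}$ is superharmonic, hence nonincreasing in $t$, and so $P\le C$. Therefore $\bar\rho=\rho_0+C$ is a radial potential, and $\bar b$ is comparable to $\beta$.

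\emph{The embedding.} Let $\iota=(y,z)=(\alpha\theta_1,\beta\theta_2)$, where $\theta_1\in\Sn^p$ and $\theta_2\in\Sn^q$. By \eqref{eq:bohm1},
\[
 \Delta y=-\frac{1-\Xi}{x\beta^2}\,y,\qquad\Delta z=-\frac{1-\omega^2x\Xi}{\beta^2}\,z .
\]
Regard the coefficients as functions of $\bar\rho$ and extend them to $(0,\infty)$. This gives (M2). Next,
\[
 \bar g=|dy|^2+\frac{1-\Xi}{x\,\Xi\,\beta^2}(y\cdot dy)^2+\beta^2g_{\Sn^q}.
\]
Near a point where $\beta=\beta_0$, use as coordinates $y$ and $\beta_0$ times a graph chart of $\Sn^q$. There $\bar g$ is uniformly equivalent to the Euclidean metric. For $j\le4$, the $j$-th derivatives of $\bar g$, $\iota/\beta_0$ and $\bar\rho/\beta_0^2$ have operator norm at most $C\beta_0^{-j}$. The formulas for the connection and the curvature tensor involve no traces, so (M1) and (M3) follow. Condition (M4) follows from
\[
 d(x,x')\le C|y-y'|+\beta\,d(\theta_2,\theta_2')\le C|\iota(x)-\iota(x')| .
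\]
The bounds of higher order hold because the system is smooth and autonomous. The other B\"ohm metric is treated by exchanging $p$ and $q$. For the cone, the same argument applies with $x\equiv x_*$ and $\bar\rho=r^2/2$.

\emph{The expansion.} At the cone, the linearization of the $(x,\omega)$ system has trace $2-n$ and determinant $2(n-2)$. Its eigenvalues are therefore $-\gamma_\pm$, and by \eqref{eq:slow} the one along the graph is $-\gamma_-$. Hence $x_*-x=c'\alpha^{-\gamma_-}+O(\alpha^{-2\gamma_-})$ with $c'>0$. Define $r$ and $v$ by
\[
 \alpha^2=\tfrac{p-1}{n-2}r^2e^{2qv},\qquad\beta^2=\tfrac{q-1}{n-2}r^2e^{-2pv}.
\]
Then $e^{2(p+q)v}=x/x_*$, and \eqref{eq:bohm2} gives $r'^2=1+O(v^2+r^2v'^2)$. This proves \eqref{eq:gc} for some $c<0$. The other B\"ohm metric has $c>0$, the cone has $c=0$, and scaling produces all remaining values.
\end{proof}

\begin{proposition}\label{prop:bryant}
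Let $n$ be large, and let $\Gamma$ act freely on $\Sn^{n-1}$ with $k=|\Gamma|\ge2$. Then the quotient by $\Gamma$ of the Bryant soliton minus its tip is a $k^{C}$-model, where $C$ is universal. Here $\bar f=0$ at the tip and $\bar\rho=n\bar f$.
\end{proposition}

\begin{proof}
Write the metric as $dt^2+\alpha^2g_N$, where $N=\Sn^{n-1}/\Gamma$. The soliton equations give $\Delta_{\bar f}\log\alpha=(n-2)/\alpha^2$ and
\[
 (n-1)(n-2)\alpha'^2+2(n-1)\alpha\alpha'\bar f'+\alpha^2\bar f'^2=(n-1)(n-2)+\alpha^2 .
\]
Set $s=\alpha^2$, $x=s/(n^2+s)$, $\mu=2\,d\bar\rho/ds$, $\eps=1/n$ and $a=(1-\eps)(1-2\eps)$. Then $\alpha'^2=(1-x)X$ and $\bar f'^2=\mu^2xX$, where
\[
 X=\frac{a(1-x)+x}{a(1-x)^2+2(1-\eps)\mu x(1-x)+\mu^2x^2}.
\]
Denoting $(1-x)\alpha\,d/d\alpha$ by a dot, we have
\[
 \dot x=2x(1-x)^2,\qquad\eps\dot\mu=\frac{1-(1-2\eps+2\eps(1-x)X)\mu}{X}.
\]
The orbit issues from $(x,\mu)=(0,1)$. By Lemma~\ref{lem:fenichel}, $\mu-1$ and $X-1$ are $O(1/n)$ in $C^6([0,1])$, and they vanish at $x=0$. Consequently
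\[
 |\nabla\bar\rho|^2=\mu^2(1-x)Xs\le(1-Cx/n)s\le2\bar\rho ,
\]
so $\bar\rho$ is a radial potential. Also $\bar b$ is comparable to $\alpha$, and $\bar b'+\bar f'\ge C^{-1}$. The functions $\alpha'$, $\mu$, $\bar f'$ and their first four derivatives with respect to $\alpha\partial_t$ are bounded by $C$. This gives (M1).

It remains to embed $N$. Let $J=C_0k^3$, where $C_0$ is a large universal integer, and define
\[
 \Psi(\theta)=2^{-J/2}(1,\theta)^{\otimes J},\qquad\iota_N=\sum_{\gamma\in\Gamma}\Psi\circ\gamma .
\]
Then $\|\nabla^j\iota_N\|\le k(CJ)^j$ for $j\le3$. The map $\Psi$ is equivariant for an orthogonal representation of $O(n)$. In an orthonormal eigenbasis of the Casimir operator, the components of $\iota_N$ are therefore eigenfunctions, with eigenvalues $\lambda_\nu\le J(J+n)$.

We claim that $|\iota_N(\theta)-\iota_N(\theta')|\ge C^{-1}d$, where $d=d_N(\theta,\theta')$. Choose lifts at distance $d$. Note that $\langle\Psi(\theta),\Psi(\theta')\rangle=\mathsf k(d)$, where $\mathsf k(d)=\cos^{2J}(d/2)\le e^{-Jd^2/4}$. Each $\gamma\ne1$ moves every point by at least $2\pi/k$, since its eigenvalues are $k$-th roots of unity other than $1$.

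If $d\ge J^{-1/2}$, pair the difference with $\Psi(\theta)$. As $d(\theta,\gamma\theta')\ge\pi/k$ for $\gamma\neq1$, the result is at least $1-e^{-1/4}-ke^{-J/k^2}\ge\frac1{10}$. If $d<J^{-1/2}$, extend the segment from $\theta'$ to $\theta$ by $J^{-1/2}$ to a point $\zeta$, and pair with $\Psi(\zeta)$. The identity element contributes $\mathsf k(J^{-1/2})-\mathsf k(J^{-1/2}+d)\ge C^{-1}\sqrt J\,d$. The other elements contribute at most $kJe^{-J/k^2}d$ in absolute value. This proves the claim.

Put $\iota=\alpha\,\iota_N$. Then (M2) holds with $K_\nu=(\lambda_\nu-n+2-\alpha'^2)/\alpha^2$, and (M3) follows from the bounds above. Finally, $|t-t'|\le C|\bi(x)-\bi(x')|$ because $\bar b$ and $\bar f$ are increasing and $\bar b'+\bar f'\ge C^{-1}$. Together with the claim, this gives (M4).
\end{proof}

\section{Convergence estimates}\label{s:conv}

In this section we establish \eqref{eq:fast} and construct the radial potential in both settings. For cones we follow the approach of Cheeger--Tian~\cite{CT} and Kr\"oncke--Szab\'o~\cite{KS}. Write $\Delta_L=\Delta+2\Rc$ and $\mathcal Bh=\dv h-\frac12d\tr h$.

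\begin{lemma}\label{lem:hom}
Let $0<\gamma<\gamma_+$. Let $h$ be a symmetric $2$-tensor on $C_{p,q}$, homogeneous with $|h|\sim r^{-\gamma}$, such that $\Delta_Lh=0$ and $\mathcal Bh=0$. Then $h=\nabla^2\phi+c\,r^{-\gamma}h_0$, where $\phi$ is homogeneous of degree $2-\gamma$, and $c=0$ unless $\gamma=\gamma_-$.
\end{lemma}

\begin{proof}
The function $\tr h$ is harmonic of degree in $(2-n,0)$, so it vanishes. Hence $\dv h=0$. Let $Y=r\partial_r$, $\xi=h(Y,\cdot)$ and $\phi=\xi(Y)$. Since $\nabla Y=\mathrm{id}$ and $\Rm(Y,\cdot)=0$, we get $\Delta\xi=0$, $\dv\xi=0$ and $\Delta\phi=0$.

The degree $\nu=2-\gamma$ of $\phi$ lies in $(4-n,2)$. If $\nu<0$, then $\phi=0$. If $\nu=0$, then $\phi$ is constant and the flux of $\xi$ through $\{r=\mathrm{const}\}$ is proportional to $r^{n-2}\phi$, so again $\phi=0$. If $\nu>0$ and $\phi\ne0$, then $\nu>1$, because the first eigenvalue of the link exceeds $n-1$. In that case we subtract $\nabla^2\phi/(\nu(\nu-1))$ from $h$. So we may assume $\phi=0$.

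Now $\xi=r^\nu\varpi$, where $\varpi$ is a coclosed $1$-form on the link with Hodge eigenvalue $\nu(\nu+n-4)<2(n-2)$. The Bochner formula forces $\varpi=0$. Thus $h=r^\nu\hat h$, where $\hat h$ is trace-free and divergence-free on the link and
\[
 (\nabla^*\nabla-2\Rc)\hat h=-\gamma(n-2-\gamma)\hat h .
\]
This operator preserves the parallel splitting of $\hat h$ into a mixed part, a trace-free part on each sphere, and $\phi_1g_1+\phi_2g_2$. It is positive on the first three parts, so they vanish. The trace and divergence conditions then make $\phi_1,\phi_2$ constant. Hence $\hat h$ is a multiple of $qg_1-pg_2$, whose eigenvalue is $-2(n-2)$.
\end{proof}

\begin{proposition}\label{prop:convcone}
Let $p,q$ be as in Proposition~\ref{prop:bohm}, and let $M$ be complete, Ricci-flat and asymptotic to $C_{p,q}$. Then $M$ has a radial potential for which \eqref{eq:fast} holds with one of the models $\bar g_c$.
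\end{proposition}

\begin{proof}
Let $\gamma^*>0$ be the supremum of all $\gamma$ such that $h=g-\bar g_c=\cO(r^{-\gamma})$ for some $c$ and some identification of the ends. Suppose that $\gamma^*<\gamma_+$, and take such a $\gamma$, generic and slightly smaller than $\gamma^*$.

We use the standard theory of weighted H\"older spaces on cones~\cite{LM}. For generic $\gamma$, the Laplacian on vector fields of growth $r^{1-\gamma}$ has a right inverse on $\{r\ge r_0\}$, bounded uniformly in $r_0$. By the contraction principle, a diffeomorphism generated by a vector field of size $\cO(r^{1-\gamma})$ arranges $\mathcal B_{\bar g_c}h=0$ near infinity. Both metrics are Ricci-flat. So, with $\gamma_1=\min\{\gamma,\gamma_-\}$, the operators of the cone satisfy
\[
 \Delta_Lh=\cO(r^{-2-\gamma-\gamma_1}),\qquad\mathcal Bh=\cO(r^{-1-\gamma-\gamma_1}).
\]
On the cone, $\Delta_L=\partial_r^2+\frac{n-1}r\partial_r-r^{-2}\mathcal L$, where $\mathcal L$ is self-adjoint. The eigenvalues of $r^2\Rc$ are at most $n-1$, so $\mathcal L>-(n-2)^2/4$. Hence the indicial roots are real and discrete, and no logarithms occur. If $\gamma$ is close enough to $\gamma^*$, separation of variables gives
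\[
 h=h_*+\cO(r^{-\gamma'}),\qquad\gamma'>\gamma^*,
\]
where $h_*$ is homogeneous of rate $\gamma^*$ and satisfies $\Delta_Lh_*=0$ and $\mathcal Bh_*=0$.

By Lemma~\ref{lem:hom}, $h_*=\nabla^2\phi+c'r^{-\gamma_-}h_0$, where $c'=0$ unless $\gamma^*=\gamma_-$. Pull $g$ back by the time-one flow of $-\frac12\nabla\phi$ and replace $c$ by $c+c'$. By \eqref{eq:gc}, the new difference decays at a rate larger than $\gamma^*$. This contradiction shows $\gamma^*\ge\gamma_+$. In particular we may take $\gamma=\frac9{10}(n-2)$.

Since $\Delta_g\bar\rho-n=\cO(r^{-\gamma})$ and $2<\gamma<n$, there is a solution of $\Delta\rho=n$ on $M$ with $\rho-\bar\rho=\cO(r^{2-\gamma})$. The function $P=|\nabla\rho|^2-2\rho$ satisfies $\Delta P=2|\nabla^2\rho-g|^2$, and $\limsup P\le0$ at infinity. Hence $P\le0$ and $\rho\ge0$. If $\rho$ vanished at a point, the strong maximum principle would give $\nabla^2\rho=g$, and $M$ would be Euclidean. So $\rho$ is a radial potential.
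\end{proof}

For cylinders we use notation from~\cite{CL}. The scalar curvature of the Bryant soliton is $r_B(\bar f)$, and the function $B$ is defined by $r_B'=-2B(r_B)$. Exponential convergence was proved by Bamler--Lai~\cite{BL} for flows asymptotic to round cylinders. We need it for quotients and with an explicit rate, so we give a direct argument.

\begin{proposition}\label{prop:convcyl}
Let $n$ be large and $\Gamma\ne\{1\}$. Let $M$ be asymptotic to $\IR\times N$, where $N=\Sn^{n-1}/\Gamma$. After adding a constant to $f$, the function $\rho=nf$ is a radial potential, and \eqref{eq:fast} holds with the model of Proposition~\ref{prop:bryant}.
\end{proposition}

\begin{proof}
The proof of \cite[Lemma~2.2]{CL} does not use that the cross-section is simply connected. It shows that $f$ is proper and bounded below, that
\[
 R\sim\frac{n-1}{2f},\qquad\langle\nabla f,\nabla R\rangle\sim-\frac{2R^2}{n-1},
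\]
and that the high level sets of $f$ converge after rescaling to the cross-section $N$. Also $|\nabla^j\Rm|=O(f^{-1-j/2})$, and the Weyl tensor satisfies $|W|=o(1/f)$.

\emph{Step 1: decay of $W$.} Let $\nu=\nabla f/|\nabla f|$, and let $a,b$ denote tangential indices. Write
\[
 \Ric=\lambda g+\lambda'\nu\otimes\nu+\mathsf T,\qquad\tr\mathsf T=\mathsf T(\nu,\nu)=0 .
\]
Then $\lambda\sim-\lambda'\sim1/(2f)$ and $\mathsf T=o(1/f)$. We have
\[
 \pm R_{ijkl}\nabla_lf=\nabla_iR_{jk}-\nabla_jR_{ik}=C_{ijk}+\frac{\nabla_iR\,g_{jk}-\nabla_jR\,g_{ik}}{2(n-1)},
\]
where the Cotton tensor $C_{ijk}$ is a multiple of $\dv W$; compare Cao--Chen~\cite{CC}. Take the $(a,\nu,\nu)$ component and the trace-free part of the $(\nu,a,b)$ component, and use $\nabla R=-2\Ric(\nabla f)$. This expresses $\nabla_aR$ and $\mathsf T$ linearly in $W$ and $\dv W$:
\begin{equation}\label{eq:TW}
 \nabla_aR,\ \mathsf T_{\nu a}=O(|\nabla W|),\qquad\mathsf T_{ab}=-(n-2)W_{\nu a\nu b}+O(|\nabla W|).
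\end{equation}
The evolution equation of the Weyl tensor~\cite{CaMa} gives
\[
 \tfrac12\Delta_f|W|^2=|\nabla W|^2-\tfrac4{n-2}W_{ijkl}R_{ik}R_{jl}+O(|W|^3).
\]
By \eqref{eq:TW}, the middle term equals
\[
 8\lambda'\sum W_{\nu a\nu b}^2+O(f^{-1}|W||\nabla W|)+o(f^{-1})|W|^2 .
\]
The Ricci contraction of $W_{abcd}$ is $-W_{\nu a\nu b}$, so $|W|^2\ge(4+\frac4{n-3})\sum W_{\nu a\nu b}^2$. Thus for each $\eps>0$, outside a compact set,
\[
 \tfrac12\Delta_f|W|^2\ge(1-\eps)|\nabla W|^2-\tfrac{n-2}{n-1}f^{-1}|W|^2 .
\]
It follows that $v=|W|^{1+\eps}$ is a subsolution of $\Delta_f+(1+\eps)\frac{n-2}{n-1}f^{-1}$ wherever it is positive. Near infinity, $f^{-1-\eps}$ and $e^{-af}$, for $0<a<1$, are strict supersolutions. Since $v=o(f^{-1-\eps})$, the maximum principle applied to $f^{1+\eps}(v-Ce^{-af})$ gives $v\le Ce^{-af}$.

Call a quantity \emph{negligible} if it is $\cO(e^{-af})$ for every $a<1$. By interpolation, $W$ is negligible. Hence so are $\mathsf T$ and $\nabla_aR$.

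\emph{Step 2: identification of the end.} The flow of $\nabla f/|\nabla f|^2$ writes the metric on the end as $(1-R)^{-1}dT^2+g_T$, where $T=f$ and $\partial_Tg_T=2\Ric/(1-R)$ on the level sets. Let $\mathsf r(T)$ be the value of $R$ along one flow line. By Step 1, $R-\mathsf r(f)$ is negligible. So is $\partial_Tg_T-2(\mathsf a'/\mathsf a)g_T$, where
\[
 \frac{\mathsf a'}{\mathsf a}=\frac{\mathsf r+\mathsf r'/2}{(n-1)(1-\mathsf r)} .
\]
Therefore $\mathsf a^{-2}g_T$ converges, with negligible error. After multiplying $\mathsf a$ by a constant, the limit is $g_N$.

The identity $\Delta_fR=-2|\Ric|^2$ shows that, up to a negligible error, $\mathsf r$ solves the equation of $r_B$:
\[
 (1-\mathsf r)\mathsf r''+\mathsf r'=-\tfrac12\mathsf r'^2-\tfrac2{n-1}\bigl(\mathsf r+\tfrac12\mathsf r'\bigr)^2 .
\]
Write $\mathsf r(T)=r_B(T+c(T))$, so that $\mathsf r'=-2B(\mathsf r)(1+c')$. As $s\to0$ we have $B(s)\sim s^2/(n-1)$ and $B'(s)\to0$. In particular $c'\to0$. Subtract the equation for $r_B$ and divide by $B(\mathsf r)$. We find that $c''+(1+o(1))c'$ is negligible. Hence $c'$ is negligible. After adding a constant to $f$, so is $c$. Then $\mathsf a$ agrees with the Bryant warping function up to a negligible error, because both are asymptotic to $\sqrt{2(n-2)T}$. This proves \eqref{eq:fast}.

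\emph{Step 3: the gradient bound.} We apply the scalar curvature comparison of Chan--Lai \cite[Lemma~4.1 and Proposition~4.3]{CL}. Its proof uses only that $f$ is proper and bounded below, $R>0$, and $R-r_B(f)=o(f^{-2})$. In our normalization it states that $f\ge0$ and $R\ge r_B(f)$. Moreover, if equality holds at one point then it holds everywhere, and in that case $\Ric=g/n$ on $\{f=0\}$.

Suppose $\min f=0$. Then equality holds at a minimum, so $|\nabla f|^2=1-r_B(f)$ on $M$. All critical points of $f$ are then nondegenerate minima, and the high level sets are spheres. This contradicts $\Gamma\ne\{1\}$. Thus $f>0$. Finally, $|\nabla\rho|^2\le n^2(1-r_B(f))\le2\rho$, where the last inequality is the gradient bound for the model.
\end{proof}

\section{The comparison map}\label{s:map}

In this section and the next, we assume the hypotheses of Theorem~\ref{thm:rigid}. \emph{From now on $C$ denotes a constant bounded by a universal power of $2\Lambda$}, and $n$ is larger than any such constant that we need. We construct a map from most of $M$ to $\bar M$ and show that the remaining set is small.

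\begin{lemma}\label{lem:u}
There is a smooth map $u:M\to\IR^d$ with $\Delta_fu_\nu=-K_\nu(\rho)u_\nu$ and $u-\iota=\cO(G^{2/3})$.
\end{lemma}

\begin{proof}
Extend $\iota$ smoothly from the end to $M$, and let $w$ be as in Lemma~\ref{lem:hardy}. By \eqref{eq:fast}, $(\Delta_f+K_\nu(\rho))\iota_\nu=\cO(wb^{-2})$. By (M2), $(\Delta_f+K_\nu(\rho))w\le-wb^{-2}$. So the Dirichlet problems for $u_\nu-\iota_\nu$ on an exhaustion are solvable, with solutions bounded by a fixed multiple of $w$. Pass to a limit and apply Schauder estimates at scale $\ell$.
\end{proof}

Put $\eta=(2\Lambda)^{-5}$. Denote points of $\IR^{d+2}$ by $U=(u,b,f)$, and regard $\ell$ as a function of $b>0$. Let $\mathcal T$ be the tube $\{b>0,\ \operatorname{dist}(U,\bi(\bar M))<\eta\ell\}$.

\begin{lemma}\label{lem:tube}
Each $U\in\mathcal T$ has a unique nearest point $\bi(\pi(U))$ on $\bi(\bar M)$. The map $\pi$ is smooth, and $\|d\pi\|\le C$.
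\end{lemma}

\begin{proof}
A nearest point exists because $\bar b$ is proper. By (M4), any two nearest points are joined by a geodesic of length at most $2\Lambda\eta\ell$. Along it, (M3) and (M4) show that the Hessian of $\frac12|U-\bi|^2$ is at least $\Lambda^{-2}-6\Lambda^3\eta\ge\frac12\Lambda^{-2}$. This gives uniqueness, and the implicit function theorem gives the rest.
\end{proof}

Now let $U=(u,b,f):M\to\IR^{d+2}$. On $U^{-1}(\mathcal T)$ define
\[
 \Phi=\pi\circ U,\qquad D=U-\bi\circ\Phi,\qquad E=D/\ell .
\]
For any map $\Phi$ into $\bar M$, we define
\[
 A^{ab}=\langle\nabla\Phi^a,\nabla\Phi^b\rangle,\qquad H=A-\bar g^{-1},\qquad\tau=\tr\nabla d\Phi+d\Phi(\nabla f)-\nabla\bar f .
\]
Thus $H=0$ exactly where $\Phi$ is a local isometry. If $F$ is a function or tensor on $\bar M$, then along $\Phi$
\begin{equation}\label{eq:chain}
 \Delta_f(F\circ\Phi)=\Delta_{\bar f}F+\nabla^2F\cdot H+\nabla_\tau F .
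\end{equation}
By Lemma~\ref{lem:u} and \eqref{eq:fast}, $\Phi$ restricts to a diffeomorphism between neighborhoods of infinity, and $H,E=\cO(G^{3/5})$. This decay makes all the integrals below finite. It also justifies the use of \eqref{eq:hardy} and of integration by parts for these quantities.

Fix a smooth nondecreasing function $\psi$ with $\psi(t)=8t$ for $t\le\frac14$ and $\psi(t)=3$ for $t\ge\frac12$. Set $L=100\Lambda^2$ and
\begin{gather*}
 \mathsf e(U)=\psi\Bigl(\frac{\operatorname{dist}(U,\bi(\bar M))^2}{\eta^2\ell^2}\Bigr),\\
 \Theta=\max\Bigl\{\frac{\|du\|^2}L,\ \frac{|u|^2}{Lb^2},\ \mathsf e(U)\Bigr\},\qquad\chi=\min\{1,(2-\Theta)_+\}.
\end{gather*}
On $\{\Theta\le2\}$ the map $\Phi$ is defined, and
\begin{equation}\label{eq:good}
 \|d\Phi\|\le C,\qquad|H|^2\le Cn,\qquad|E|\le1,\qquad\mathsf e(U)=8|E|^2/\eta^2 .
\end{equation}
In the tube we have $|u|\le3\Lambda b$ and $\|du\|\le\Lambda(1+|H|)^{1/2}+\ell|\nabla E|+|E|$. By the choice of $L$, it follows that
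\begin{equation}\label{eq:detect}
 |H|^2+|E|^2+\ell^2|\nabla E|^2\ge\eta^2/16\qquad\text{on }\{\tfrac12<\Theta\le2\},
\end{equation}
and that $\Theta<\frac12$ near infinity. We write
\[
 \cH=\int\chi^2|H|^2\ell^{-2},\qquad\cJ=\int|\nabla\chi|^2,\qquad\mathsf m(t)=\int_{\{\Theta>t\}}\ell^{-2}.
\]

\begin{lemma}\label{lem:tension}
We have
\[
 \int\chi^2\bigl(|\nabla E|^2+n^2|E|^2\ell^{-2}\bigr)\le C\bigl(\cJ+\cH/n\bigr),\qquad\int\chi^2|\tau|^2\le Cn(\cH+\cJ).
\]
\end{lemma}

\begin{proof}
We work on $\{\Theta\le2\}$, where $b$ and $\bar b\circ\Phi$ are comparable. Put
\[
 Z=\ell^{-1}\bigl(\sqrt n\,|H|+\sqrt n\,\ell|\nabla E|+n|E|\bigr).
\]
We have
\begin{equation}\label{eq:DeltaU}
 \Delta_fU=\Bigl(-K_\nu(\rho)u_\nu,\ \frac{n-|\nabla b|^2}b,\ \sigma\Bigr),
\end{equation}
and $\bi$ satisfies the same system on $\bar M$. Hence (M2) and (M3) give
\[
 |\Delta_fU-(\Delta_{\bar f}\bi)\circ\Phi|\le Cn|D|\ell^{-2}+C(|H|+|\nabla D|)\ell^{-1}\le CZ .
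\]
By \eqref{eq:chain} and \eqref{eq:nuclear}, it follows that
\begin{equation}\label{eq:D1}
 |\Delta_fD+d\bi(\tau)|\le CZ .
\end{equation}
Next apply $\Delta_f$ to the orthogonality relation $\langle D,d\bi\rangle=0$. For any vector $X$ tangent to $\bar M$ at the image point,
\begin{multline*}
 -\langle\Delta_fD,d\bi(X)\rangle=2\sum_j\langle\nabla_jD,\nabla^2\bi(d\Phi(e_j),X)\rangle\\
 +\langle D,\nabla^3\bi(A,X)+\nabla^2\bi(\tau+\nabla\bar f,X)\rangle .
\end{multline*}
Take $X=\tau$ and use $|\nabla\bar f|\le\sigma\le n/\ell$. The right side is then bounded by $CZ|\tau|+2\Lambda\eta|\tau|^2$. Combining this with \eqref{eq:D1} and $|d\bi(\tau)|\ge\Lambda^{-1}|\tau|$, we obtain $|\tau|+|\Delta_fD|\le CZ$. By \eqref{eq:ell}, $|\Delta_fE|\le CZ/\ell$.

Let $Y^2=\int|\nabla(\chi E)|^2$. Then
\[
 Y^2=\int|\nabla\chi|^2|E|^2-\int\chi^2\langle E,\Delta_fE\rangle .
\]
By \eqref{eq:hardy}, $\int\chi^2|E|^2\ell^{-2}\le Cn^{-2}Y^2$. Also $\int\chi^2|\nabla E|^2\le2Y^2+2\cJ$. Hence
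\[
 Y^2\le\cJ+Cn^{-1/2}Y\bigl(\cH^{1/2}+Y+\cJ^{1/2}\bigr).
\]
For large $n$ this gives $Y^2\le C(\cJ+\cH/n)$, which proves the first estimate. The second follows from $|\tau|\le CZ$.
\end{proof}

The next lemma uses no information about the geometry of the bad set.

\begin{lemma}\label{lem:bad}
We have $\cJ+\mathsf m(1)\le Cn^{-2}\cH$.
\end{lemma}

\begin{proof}
We first show that, in the sense of distributions on $M$,
\begin{equation}\label{eq:Theta}
 \Delta_f\Theta\ge-Cn(1+\Theta)\ell^{-2}.
\end{equation}
The function $\Theta$ is the supremum of the smooth functions $|\nabla\langle\xi,u\rangle|^2/L$ over unit vectors $\xi\in\IR^d$, together with $|u|^2/(Lb^2)$ and $\mathsf e(U)$. It suffices to bound the Laplacian of each from below by the right side of \eqref{eq:Theta}.

Since $\Ric=\nabla^2f$, the Bochner formula and (M2) give
\[
 \Delta_f|\nabla\langle\xi,u\rangle|^2\ge2\bigl\langle\nabla\Delta_f\langle\xi,u\rangle,\nabla\langle\xi,u\rangle\bigr\rangle\ge-Cnb^{-2}\|du\|\bigl(\|du\|+|u|/b\bigr).
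\]
Direct computation gives $\Delta_f(|u|^2/b^2)\ge-Cnb^{-2}(\|du\|^2+|u|^2/b^2)$. By Lemma~\ref{lem:tube}, the first and second derivatives of $\mathsf e$ have operator norms at most $C\ell^{-1}$ and $C\ell^{-2}$. So \eqref{eq:DeltaU} gives
\[
 |\Delta_f\mathsf e(U)|\le Cn\ell^{-2}\bigl(1+\|du\|^2+|u|/b\bigr).
\]
This proves \eqref{eq:Theta}.

For $t\in\{\frac12,1\}$, test \eqref{eq:Theta} against the compactly supported function $\varphi=(\Theta-t)_+$. By \eqref{eq:hardy},
\[
 \int|\nabla\varphi|^2\le Cn\int(\varphi^2+\varphi)\ell^{-2}\le\frac Cn\int|\nabla\varphi|^2+C\Bigl(\mathsf m(t)\int|\nabla\varphi|^2\Bigr)^{1/2}.
\]
Hence $\int|\nabla\varphi|^2\le C\mathsf m(t)$. Taking $t=1$ gives $\cJ\le C\mathsf m(1)$. Taking $t=\frac12$ and using \eqref{eq:hardy} again gives
\[
 \mathsf m(1)\le4\int(\Theta-\tfrac12)_+^2\,\ell^{-2}\le Cn^{-2}\mathsf m(\tfrac12).
\]
By \eqref{eq:detect} and Lemma~\ref{lem:tension}, $\mathsf m(\frac12)-\mathsf m(1)\le C(\cH+\cJ)$. Therefore $\mathsf m(1)\le Cn^{-2}(\cH+\mathsf m(1))$, and the last term can be absorbed.
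\end{proof}

\section{The Bochner identity and rigidity}\label{s:bochner}

In this section we complete the proofs. We weight the Eells--Sampson formula~\cite{ES} by the tensor
\[
 T=\bar g-\tfrac2n\nabla^2\bar\rho .
\]
This choice makes the linear terms cancel and the flux at infinity vanish. The flux computation is modeled on the conserved charges of Abbott--Deser~\cite{AD}.

If $\sigma=1$, then $\nabla^2\bar\rho=n\overline{\Ric}$. If $\sigma=0$, then $\nabla^2\bar\rho$ is divergence-free and annihilated by $\Delta_L$. In both cases,
\begin{equation}\label{eq:T}
 \Delta_{\bar f}T+2\Rc T=2\overline{\Ric},\qquad\dv_{\bar f}T=d\bar f .
\end{equation}
By (M1), $\frac12\bar g\le T\le2\bar g$, and $\|\nabla^jT\|\le C\bar b^{-j}$ for $j=1,2$. Define a vector field by
\[
 \cV=\tfrac12T_{ab}\nabla H^{ab}-\tfrac12\nabla_cT_{ab}H^{ab}\nabla\Phi^c-T_{ab}\tau^a\nabla\Phi^b+\nabla(\bar f\circ\Phi-f).
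\]

\begin{lemma}\label{lem:identity}
Let $g$ be any metric, $f$ any function and $\Phi$ any map into $\bar M$. Put $\mathsf S=\Ric-\nabla^2f$. Then
\begin{equation}\label{eq:identity}
 \dv_f\cV=T_{ab}\langle\nabla d\Phi^a,\nabla d\Phi^b\rangle+T_{ab}\mathsf S(\nabla\Phi^a,\nabla\Phi^b)+\sigma-\Delta_ff-Q,
\end{equation}
where
\begin{multline*}
 Q=T(\tau,\tau)+\langle T,(\Rc H)H\rangle+\tfrac12\nabla_c\nabla_dT_{ab}H^{cd}H^{ab}\\
 +\tfrac12\nabla_\tau T\cdot H+\nabla_cT_{ab}\tau^aH^{bc}.
\end{multline*}
\end{lemma}

\begin{proof}
Commuting derivatives and using $\Rc\bar g=\nabla^2\bar f$ gives
\[
 \Delta_fd\Phi=\nabla\tau+d\Phi\circ\mathsf S-(\Rc H)\circ d\Phi .
\]
Put $I=\frac12\nabla_cT_{ab}\langle\nabla\Phi^c,\nabla H^{ab}\rangle$ and $I'=T_{ab}\langle\nabla\tau^a,\nabla\Phi^b\rangle$. By this formula and \eqref{eq:chain}, the weighted divergences of the four terms of $\cV$ are, in order,
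\begin{gather*}
 I+I'+T_{ab}\langle\nabla d\Phi^a,\nabla d\Phi^b\rangle+T_{ab}\mathsf S(\nabla\Phi^a,\nabla\Phi^b)-\Rc T\cdot H-\langle T,(\Rc H)H\rangle,\\
 -I-\tfrac12\bigl(\Delta_{\bar f}T+\nabla^2T\cdot H+\nabla_\tau T\bigr)\cdot H,\\
 -I'-T(\tau,\tau)-(\dv_{\bar f}T)(\tau)-\nabla_cT_{ab}\tau^aH^{bc},\\
 \sigma-\Delta_ff+\overline{\Ric}\cdot H+d\bar f(\tau).
\end{gather*}
In the sum, the terms linear in $H$ and $\tau$ cancel by \eqref{eq:T}.
\end{proof}

\begin{lemma}\label{lem:flux}
For the map $\Phi$ of Section~\ref{s:map}, the weighted flux of $\cV$ through $\{\bar b\circ\Phi=b_1\}$ tends to zero as $b_1\to\infty$.
\end{lemma}

\begin{proof}
For an arbitrary pair $(g,f)$, put $\mathsf P=\tr\mathsf S+\sigma-\Delta_ff$. The weighted Bianchi identity reads $\dv_f\mathsf S=\frac12d\mathsf P$. Take $\Phi=\mathrm{id}$, and denote by a prime the linearization at $(\bar g,\bar f)$ in a direction $(h,\varphi)$. Linearizing \eqref{eq:identity} and using $\Delta_{\bar f}\bar\rho=n$, we find
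\[
 \dv_{\bar f}\cV'=\mathsf P'-\tfrac2n\langle\nabla^2\bar\rho,\mathsf S'\rangle=-\tfrac2n\dv_{\bar f}\bigl((\mathsf S'-\tfrac12\mathsf P'\bar g)\nabla\bar\rho\bigr).
\]
Thus $\cV'+\frac2n(\mathsf S'-\frac12\mathsf P'\bar g)\nabla\bar\rho$ is divergence-free for every $(h,\varphi)$. Its flux through $\{\bar b=b_1\}$ is unchanged if we cut off $(h,\varphi)$ further inside. Hence this flux is zero.

Now identify the ends by $\Phi$, and take $h=g-\bar g$ and $\varphi=f-\bar f$. These are $\cO(G^{3/5})$. Since $\mathsf S=0$ and $\mathsf P=0$ on $M$, both $\mathsf S'$ and $\mathsf P'$ are $\cO(G^{6/5}\ell^{-2})$. Similarly, $\cV-\cV'=\cO(G^{6/5}\ell^{-1})$. The level set has weighted area $O(b_1^{n-1}e^{\bar f})$. So the flux of $\cV$ is $O(G^{1/5})$ if $\sigma=0$, and $O(b_1^nG^{1/5})$ if $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
On $M$ we have $\mathsf S=0$ and $\Delta_ff=\sigma$. Apply \eqref{eq:nuclear} once for each factor of $H$ in $Q$. On the support of $\chi$, \eqref{eq:identity} then gives
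\[
 \dv_f\cV\ge\tfrac12|\nabla d\Phi|^2-C|\tau|^2-Cn|H|^2\ell^{-2}.
\]
By \eqref{eq:good}, $|\nabla H|\le C|\nabla d\Phi|$ there. The function $f-\bar f\circ\Phi$ is a component of $D=\ell E$. It vanishes if $\sigma=0$, and $\ell\le n$ if $\sigma=1$. Hence
\[
 |\cV|\le C\sqrt n\,|\nabla d\Phi|+C|\tau|+C\sqrt n\,|H|\ell^{-1}+n\bigl(|\nabla E|+|E|\ell^{-1}\bigr).
\]
By Lemma~\ref{lem:flux}, $\int\chi^2\dv_f\cV=-2\int\chi\langle\nabla\chi,\cV\rangle$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:tension} now yield
\[
 \int\chi^2|\nabla d\Phi|^2\le Cn(\cH+\cJ).
\]
Apply \eqref{eq:hardy} to $\chi|H|$, and use $|H|^2\le Cn$ and Lemma~\ref{lem:bad}. We obtain
\[
 n^2\cH\le C\int\chi^2|\nabla d\Phi|^2+Cn\cJ\le Cn\cH .
\]
Since $\cH$ is finite and $n>C$, we conclude that $\cH=0$.

By Lemma~\ref{lem:bad}, the open set $\{\Theta>1\}$ is empty. So $\chi\equiv1$, the map $\Phi$ is defined on all of $M$, and it is a local isometry. As $M$ is complete, $\Phi$ is a Riemannian covering. Lemma~\ref{lem:tension} gives $E=0$, so $\bar b\circ\Phi=b$. Since $\Phi$ is injective near infinity, the covering has one sheet.
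\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bohm}]
By Proposition~\ref{prop:convcone}, after rescaling, $M$ satisfies \eqref{eq:fast} with one of the three models of Proposition~\ref{prop:bohm}. Their constant $\Lambda$ depends only on $\Lambda_0$. For large $n$, Theorem~\ref{thm:rigid} shows that $M$ is isometric to this model. The cone minus its vertex is incomplete, so the model is a B\"ohm metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quot}]
Suppose that such a soliton $M$ exists, and let $k=|\Gamma|$. If $\delta$ is small, then $2\le k\le n^\delta$ forces $n$ to be large and $n\ge(2k^C)^{A_0}$, where $C$ is the universal constant of Proposition~\ref{prop:bryant}. By that proposition, Proposition~\ref{prop:convcyl} and Theorem~\ref{thm:rigid}, $M$ is isometric to a quotient of the Bryant soliton with its tip removed. This contradicts the completeness of $M$.
\end{proof}

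\end{document}
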